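\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\begin{document}

\title{Maximum Likelihood in Analytic Models without the Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In mixtures, neural networks and other models with singular Fisher information, the standard bound on the worst-case squared Hellinger risk of maximum likelihood is $(\log n)/n$, while the standard lower bound is $1/n$. We remove the logarithm for every model whose densities are, up to a common factor, an analytic function of a bounded parameter and a bounded statistic. The parameter need not be identified and the densities may vanish. The constant depends neither on the true parameter nor on the distribution of any covariates. For finite mixtures of exponential families with compact parameter sets, we obtain the bound $(\log\log n)/n$. We then determine the exact rate for finite Gaussian mixtures with bounded means and covariance eigenvalues in $[a,b]$. The minimax risk is of order $1/n$ if $b<2a$ and of order $(\log\log n)/n$ if $b\geq 2a$, and maximum likelihood attains it in both cases. The main tool is a finite generation property of analytic families that holds uniformly over all rescalings of their members.
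\end{abstract}

\section{Introduction}

Let $\{p_\theta:\theta\in\Theta\}$, $\Theta\subset\mathbb R^d$, be a family of probability densities with respect to a $\sigma$-finite measure $\nu$ on a space $\mathcal Z$. Let $\hat\theta_n$ be a maximum likelihood estimator (MLE) computed from independent draws $Z_1,\dots,Z_n$ from $p_{\theta_0}$. Our subject is the order of the worst-case risk
\begin{equation}\label{eq:risk}
\mathcal R_n:=\sup_{\theta_0\in\Theta}E_{\theta_0}\big[h^2(p_{\hat\theta_n},p_{\theta_0})\big]~,\qquad\text{where}\qquad h^2(p,q):=\int(\sqrt p-\sqrt q)^2\,d\nu~.
\end{equation}
In regular models $\mathcal R_n$ is of order $1/n$.

Many widely used models are not regular. Section \ref{sec:examples} describes four: (i) Gaussian mixtures; (ii) neural network classifiers; (iii) mixtures of experts; and (iv) squared series densities. In the first three, the Fisher information degenerates on a complicated subset of $\Theta$, and in the fourth the densities have zeros that move with $\theta$. The usual analysis of such models inserts a global bracketing entropy bound into the theorems of Birg\'e and Massart (1993), Wong and Shen (1995) or van de Geer (2000), and yields $\mathcal R_n\lesssim(\log n)/n$. A local entropy bound would remove the logarithm. The difficulty is that the shape of a small Hellinger ball changes abruptly as its center approaches a singularity, and \eqref{eq:risk} requires a bound that holds for all centers.

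We begin with a result about analytic functions. Let $g(u,\theta)$ be analytic on a compact set. Lemma \ref{lem:generation} shows that any finite collection of functions $\theta\mapsto w_ig(u_i,\theta)$ is controlled, along with its increments, by a bounded number of its own members. The bound does not depend on the size of the collection, on the points $u_i$, or on the weights $w_i$. Because the weights are arbitrary, the lemma can be applied after a Hellinger ball has been divided pointwise by its own envelope, so the shape of the ball never has to be described.

Section \ref{sec:rates} draws the statistical consequences. If $p_\theta(z)=w(z)g(\xi(z),\theta)$ for a statistic $\xi$ with values in a compact set, then $\mathcal R_n\leq C/n$ with a constant that depends on $g$ and its domain alone (Theorem \ref{thm:compact}). The same rate holds for analytic models with a square-integrable envelope (Theorem \ref{thm:envelope}). A finite mixture of exponential families can, after truncation, be cut into $(\log n)^{O(1)}$ pieces that share a single $g$. This gives $\mathcal R_n\lesssim(\log\log n)/n$ (Theorem \ref{thm:tilt}). For Gaussian mixtures these bounds are exact. No estimator avoids the iterated logarithm once the largest admissible variance is at least twice the smallest, and below that threshold the MLE has risk of order $1/n$ (Theorem \ref{thm:gaussian}).

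Much is known when $\theta_0$ is held fixed. Watanabe (2009) uses resolution of singularities to show that the MLE in an analytic model, under integrability conditions, has generalization error of order $1/n$. Liu and Shao (2003) derive limit laws for likelihood ratios under loss of identifiability, and Gassiat and van Handel (2014) bound the local bracketing entropy of location mixtures. More recently, Muta and Imaizumi (2026) bound covering numbers near a given optimum in terms of the local real log canonical threshold. The constants in these results depend on the true distribution, including the distribution of any covariates, so they do not bound \eqref{eq:risk}.

The closest uniform result is due to Doss, Wu, Yang and Zhou (2023). They bound the local Hellinger entropy of Gaussian mixtures with a known common covariance, and deduce that the estimator of Le Cam (1973) and Birg\'e (1983) attains the parametric rate. Their bound for the MLE carries a logarithm, and they leave its optimality open. The case $a=b$ of Theorem \ref{thm:gaussian} settles this in every fixed dimension; unlike them, we do not track how the constant depends on the dimension. For unknown covariances and for mixtures of experts, the best uniform bound on the MLE that we know is $(\log n)/n$, from the entropy calculations used by Ho and Nguyen (2016) and Nguyen, Nguyen and Ho (2023). Our lower bound uses many nearly orthogonal scores, as Hartigan (1985) did to show that the likelihood ratio diverges when the means are unbounded. That a variance ratio of two is the threshold for finite Fisher information in the mixing weight is known from the testing literature; see Chen and Li (2009). To our knowledge, its effect on the minimax rate over a compact parameter set is new.

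Section \ref{sec:examples} presents the examples, Section \ref{sec:finite} the finite generation property, and Section \ref{sec:rates} the rates. Every proof is given in the Appendix. Throughout, $\|\cdot\|$ is the maximum norm, and a function is \emph{analytic on} a compact set if it is real analytic on a neighborhood of that set.

\section{Examples}\label{sec:examples}

\begin{example}[Gaussian mixtures]\label{eg:gauss}
Fix $q\geq1$, $k\geq2$, $r>0$ and $0<a\leq b$. With $\phi(\cdot;\mu,\Sigma)$ denoting the $N(\mu,\Sigma)$ density on $\mathbb R^q$, let
\[ p_\theta(y)=\sum_{j=1}^k\pi_j\,\phi(y;\mu_j,\Sigma_j)~. \]
The weights $\pi_j$ range over the whole simplex, the means have Euclidean norm at most $r$, and the eigenvalues of each $\Sigma_j$ lie in $[a,b]$. No separation between the components is imposed.
\end{example}

\begin{example}[Neural network classifiers]\label{eg:net}
Let $Z=(X,Y)$, where $Y\in\{1,\dots,k\}$ and $X$ has an arbitrary distribution $P_X$ on a fixed compact set. Let $f(x,\theta)\in\mathbb R^k$ be a network with a fixed architecture, weights $\theta$ in a compact set, and an analytic activation such as $\tanh$, softplus or GELU. With $\nu$ the product of $P_X$ and counting measure, set
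\[ p_\theta(x,y)=\frac{\exp f_y(x,\theta)}{\sum_{j=1}^k\exp f_j(x,\theta)}~. \]
The MLE minimizes the cross-entropy loss and does not require knowledge of $P_X$.
\end{example}

\begin{example}[Mixtures of experts]\label{eg:moe}
Let $X$ be as in Example \ref{eg:net}, let $Y$ be real, and let $\nu$ be the product of $P_X$ and Lebesgue measure. As in Nguyen, Nguyen and Ho (2023), consider
\[ p_\theta(x,y)=\sum_{j=1}^k\frac{\exp(\gamma_j'x)}{\sum_l\exp(\gamma_l'x)}\,\phi(y;\beta_j'x,\sigma_j^2)~, \]
where $x$ may include a constant and $(\gamma_j,\beta_j,\log\sigma_j)_{j\leq k}$ ranges over a compact set.
\end{example}

\begin{example}[Squared series densities]\label{eg:snp}
Let the coordinates of $e:\mathcal Z\to\mathbb R^d$ be orthonormal in $L^2(\nu)$, and let $p_\theta(z)=(\theta'e(z))^2$ for $\theta$ in the Euclidean unit sphere. Hermite functions give densities of the type studied by Gallant and Nychka (1987). We allow $e$ to be unbounded and merely measurable.
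\end{example}

\section{A Finiteness Property of Analytic Families}\label{sec:finite}

The ring of germs of analytic functions is Noetherian, so near any point the functions $g(u,\cdot)$ are combinations of finitely many of them. This is not enough for our purposes, since rescaling the functions can make the coefficients arbitrarily large. The next lemma shows that bounded coefficients can be restored by choosing new generators, and that the number of generators stays bounded.

\begin{lemma}\label{lem:generation}
Let $\mathcal U$ and $\bar\Theta$ be compact subsets of Euclidean spaces, and let $g$ be analytic on $\mathcal U\times\bar\Theta$. There is an integer $N\geq1$ with the following property. Let $I$ be a finite set, and let $F_i(\theta):=w_ig(u_i,\theta)$ with $w_i\in\mathbb R$ and $u_i\in\mathcal U$ for $i\in I$. Then there is $J\subseteq I$ with $|J|\leq N$ such that, for all $i\in I$ and $\theta,\theta'\in\bar\Theta$,
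\begin{align}
|F_i(\theta)|&\leq N\max_{j\in J}|F_j(\theta)|~,\label{eq:gen1}\\
|F_i(\theta)-F_i(\theta')|&\leq N\max_{j\in J}|F_j(\theta)-F_j(\theta')|+N\|\theta-\theta'\|\max_{j\in J}|F_j(\theta)|~.\label{eq:gen2}
\end{align}
\end{lemma}

A maximum over the empty set is read as zero. The proof resembles Gaussian elimination with complete pivoting. We select the largest member of the collection, divide all the others by it, select the largest remainder, and repeat. The division is that of Grauert and Hironaka; see Bierstone and Milman (1987). Normalizing each pivot by its largest Taylor coefficient, as in Denef and van den Dries (1988), keeps the pivots within compact analytic families.

Two simple cases show what the lemma says and where it stops.

\begin{example}
Let $g(u,\theta)=u'\theta$ on $\mathbb R^d\times\mathbb R^d$. Among the vectors $w_iu_i$, choose a basis of their span with maximal volume. By Cramer's rule, every $w_iu_i$ is a combination of this basis with coefficients in $[-1,1]$. Hence $N=d$ suffices.
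\end{example}

\begin{example}\label{eg:exp}
Let $g(u,\theta)=e^{u\theta}$ and $\bar\Theta=[0,1]$, but allow $u$ to be unbounded. For $0\leq i\leq N$, take $u_i=iL/N$ and $w_i=\exp(-u_i^2/(2L))$. At $\theta=i/N$, the function $F_i$ exceeds each of the other $N$ functions by a factor of at least $\exp(L/(2N^2))$. Thus \eqref{eq:gen1} fails for large $L$, and compactness of $\mathcal U$ cannot be dropped.
\end{example}

\section{The Rates}\label{sec:rates}

Suppose that $Z_1,\dots,Z_n$ are independent with density $p_0$. We bound the single statistic
\begin{equation}\label{eq:Sn}
S_n:=\sup_{\theta\in\Theta}\bigg\{\sum_{i=1}^n\log\frac{p_\theta(Z_i)}{p_0(Z_i)}+\frac n{16}\,h^2(p_\theta,p_0)\bigg\}~.
\end{equation}
If $p_0$ belongs to the model, the sum in \eqref{eq:Sn} is nonnegative at $\hat\theta_n$. Therefore $nh^2(p_{\hat\theta_n},p_0)\leq16S_n$, and the maximized log likelihood ratio is at most $S_n$.

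\subsection{Models with the Parametric Rate}

\begin{assumption}\label{ass:compact}
There are compact sets $\mathcal U$ and $\bar\Theta\supseteq\Theta$, a function $g$ analytic on $\mathcal U\times\bar\Theta$, and measurable maps $\xi:\mathcal Z\to\mathcal U$ and $w:\mathcal Z\to[0,\infty)$ such that $p_\theta(z)=w(z)g(\xi(z),\theta)$ for all $z\in\mathcal Z$ and $\theta\in\Theta$.
\end{assumption}

\noindent Assumption \ref{ass:compact} involves no identification, rank, positivity or moment condition. Example \ref{eg:net} satisfies it with $w=1$ and with $\xi(x,y)$ consisting of $x$ and the $y$th unit vector. Example \ref{eg:snp} satisfies it with $w=(1+\|e\|)^2$, $\xi=e/(1+\|e\|)$ and $g(u,\theta)=(u'\theta)^2$. Rescaling an unbounded vector into a compact set in this way is the normalization of Charnes and Cooper (1962), which Bai et al.\ (2026) apply to unbounded linear systems. It appears twice more in our proofs.

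\begin{theorem}\label{thm:compact}
Suppose Assumption \ref{ass:compact} holds. There is $C<\infty$, depending only on $(g,\mathcal U,\bar\Theta)$, such that for every density $p_0$, inside the model or not, and all $n\geq1$ and $t\geq0$,
\begin{equation}\label{eq:tail}
P\{S_n>t\}\leq Ce^{-t/C}~.
\end{equation}
In particular, $\mathcal R_n\leq16C^2/n$.
\end{theorem}

The constant does not depend on $\nu$, $w$ or $\xi$. In Example \ref{eg:net}, the rate $1/n$ thus holds uniformly over the true weights and over all covariate distributions.

Our second assumption dispenses with the bounded statistic and asks for an envelope.

\begin{assumption}\label{ass:envelope}
$\Theta$ is compact. For each $z$, the map $\theta\mapsto p_\theta(z)$ extends holomorphically to a fixed open set $\Omega\subset\mathbb C^d$ containing $\Theta$. The extension is measurable in $z$ and satisfies $|p_\theta(z)|\leq M(z)$ on $\Omega$, where $\sup_{\theta\in\Theta}\int M^2/p_\theta\,d\nu<\infty$.
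\end{assumption}

\noindent Assumption \ref{ass:envelope} is in the spirit of the conditions of Watanabe (2009), imposed at all true values at once.

\begin{theorem}\label{thm:envelope}
Suppose Assumption \ref{ass:envelope} holds. There is $C<\infty$ such that \eqref{eq:tail} holds for every $p_0$ in the model and all $n\geq1$ and $t\geq0$. In particular, $\mathcal R_n\leq16C^2/n$.
\end{theorem}

\subsection{Mixtures of Exponential Families}

Our third assumption lets the parameter act exponentially on an unbounded statistic.

\begin{assumption}\label{ass:tilt}
With $\mathcal U$, $\bar\Theta$, $\xi$ and $w$ as in Assumption \ref{ass:compact}, there are $g_1,\dots,g_k$ analytic on $\mathcal U\times\bar\Theta$, a measurable $T:\mathcal Z\to\mathbb R^m$, a constant $A\geq1$ and continuous maps $\eta_j:\Theta\to[-A,A]^m$ such that
\[ p_\theta(z)=w(z)\sum_{j=1}^kg_j(\xi(z),\theta)\exp\{\eta_j(\theta)'T(z)\}~, \]
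and $\sup_{\theta\in\Theta}P_\theta\{\|T\|>x\}\leq Ae^{-x/A}$ for all $x\geq0$.
\end{assumption}

\noindent Assumption \ref{ass:tilt} holds for finite mixtures of any exponential family whose natural parameters range over a compact subset of the interior of the natural parameter space. It holds in Example \ref{eg:gauss} with $T(y)=(y,yy')$. It holds in Example \ref{eg:moe} with $\xi(x,y)=x$ and $T(x,y)=(y^2,yx)$, for a constant $A$ that is the same for all $P_X$.

\begin{theorem}\label{thm:tilt}
Suppose Assumption \ref{ass:tilt} holds. There is $C<\infty$, depending only on $(g_1,\dots,g_k,\mathcal U,\bar\Theta,m,A)$, such that for every $p_0$ in the model and all $n\geq3$ and $t\geq0$,
\[ P\{S_n>C(\log\log n+t)\}\leq Ce^{-t}~. \]
In particular, $\mathcal R_n=O((\log\log n)/n)$.
\end{theorem}

The proof applies Theorem \ref{thm:compact} to submodels in which $\nu$, $w$ and $\xi$ all change with $n$. The fact that the constant in that theorem depends only on $g$ and its domain is therefore needed even for a single model without covariates.

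\subsection{The Exact Rate for Gaussian Mixtures}

The last result shows that the preceding bounds cannot be improved. The infimum in its statement is over all density estimators based on $n$ observations.

\begin{theorem}\label{thm:gaussian}
In Example \ref{eg:gauss}, define
\[ r_n:=\begin{cases}1/n,&\text{if }b<2a~,\\ (\log\log n)/n,&\text{if }b\geq2a~.\end{cases} \]
There are $0<c\leq C<\infty$, depending only on $(q,k,r,a,b)$, such that for all $n\geq3$,
\[ c\,r_n\leq\inf_{\hat p}\sup_{\theta_0\in\Theta}E_{\theta_0}\big[h^2(\hat p,p_{\theta_0})\big]\leq\mathcal R_n\leq C\,r_n~. \]
\end{theorem}

\begin{remark}
Rates for the mixing distribution are usually derived by bounding a power of a Wasserstein distance by a multiple of $h$, or of a weaker distance; see Ho and Nguyen (2016) and Heinrich and Kahn (2018). Any such inequality can be combined with Theorems \ref{thm:compact}--\ref{thm:tilt}. The factor $\log n$ in the resulting rate for the MLE then disappears or becomes $\log\log n$.
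\end{remark}

\begin{remark}
Under Assumption \ref{ass:compact} or \ref{ass:envelope}, the log likelihood ratio statistic exceeds $C\log(C/\alpha)$ with probability at most $\alpha$, at every sample size and every true parameter. Our constants come from compactness arguments, however, and are not explicit. We make no claim about their growth with $d$.
\end{remark}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Alexander, K.~S. (1987). Rates of growth and sample moduli for weighted empirical processes indexed by sets. \emph{Probab. Theory Related Fields} 75, 379--423.
\item Bai, Y., Ponomarev, K., Tabord-Meehan, M., Santos, A., Shaikh, A.~M. and Torgovitsky, A. (2026). Inference for linear systems with unknown coefficients. arXiv:2604.24904.
\item Bierstone, E. and Milman, P.~D. (1987). Relations among analytic functions I. \emph{Ann. Inst. Fourier} 37, 187--239.
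\item Birg\'e, L. (1983). Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete} 65, 181--237.
\item Birg\'e, L. and Massart, P. (1993). Rates of convergence for minimum contrast estimators. \emph{Probab. Theory Related Fields} 97, 113--150.
\item Charnes, A. and Cooper, W.~W. (1962). Programming with linear fractional functionals. \emph{Naval Res. Logist. Quart.} 9, 181--186.
\item Chen, J. and Li, P. (2009). Hypothesis test for normal mixture models: the EM approach. \emph{Ann. Statist.} 37, 2523--2542.
\item Denef, J. and van den Dries, L. (1988). $p$-adic and real subanalytic sets. \emph{Ann. of Math.} 128, 79--138.
\item Doss, N., Wu, Y., Yang, P. and Zhou, H.~H. (2023). Optimal estimation of high-dimensional Gaussian location mixtures. \emph{Ann. Statist.} 51, 62--95.
\item Gallant, A.~R. and Nychka, D.~W. (1987). Semi-nonparametric maximum likelihood estimation. \emph{Econometrica} 55, 363--390.
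\item Gassiat, E. and van Handel, R. (2014). The local geometry of finite mixtures. \emph{Trans. Amer. Math. Soc.} 366, 1047--1072.
\item Hanneke, S. and Yang, L. (2015). Minimax analysis of active learning. \emph{J. Mach. Learn. Res.} 16, 3487--3602.
\item Hartigan, J.~A. (1985). A failure of likelihood asymptotics for normal mixtures. In \emph{Proceedings of the Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer}, vol.~II, 807--810.
\item Heinrich, P. and Kahn, J. (2018). Strong identifiability and optimal minimax rates for finite mixture estimation. \emph{Ann. Statist.} 46, 2844--2870.
\item Ho, N. and Nguyen, X. (2016). Convergence rates of parameter estimation for some weakly identifiable finite mixtures. \emph{Ann. Statist.} 44, 2726--2755.
\item Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.} 1, 38--53.
\item Liu, X. and Shao, Y. (2003). Asymptotics for likelihood ratio tests under loss of identifiability. \emph{Ann. Statist.} 31, 807--832.
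\item Muta, A. and Imaizumi, M. (2026). Singularity-induced local complexity for high-dimensional learning models. arXiv:2611.02428.
\item Nguyen, H., Nguyen, T. and Ho, N. (2023). Demystifying softmax gating function in Gaussian mixture of experts. \emph{Adv. Neural Inf. Process. Syst.} 36.
\item van de Geer, S. (2000). \emph{Empirical Processes in M-Estimation}. Cambridge University Press.
\item Watanabe, S. (2009). \emph{Algebraic Geometry and Statistical Learning Theory}. Cambridge University Press.
\item Wong, W.~H. and Shen, X. (1995). Probability inequalities for likelihood ratios and convergence rates of sieve MLEs. \emph{Ann. Statist.} 23, 339--362.
\end{list}}

\appendix

\section{Proofs of Main Results}

We use four classical facts.
\begin{itemize}
\item The ring of germs of holomorphic functions at a point is a Noetherian local ring.
\item (Krull) In such a ring, with maximal ideal $\mathfrak m$, every ideal $\mathcal I$ equals $\bigcap_l(\mathcal I+\mathfrak m^l)$.
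\item (Dickson) There is no infinite sequence $\alpha_1,\alpha_2,\ldots$ in $\mathbb N^d$ with $\alpha_j\notin\bigcup_{l<j}(\alpha_l+\mathbb N^d)$ for all $j$. Here $0\in\mathbb N$.
\item (Fano) If $J\geq2$ distributions each have Kullback--Leibler divergence at most $\beta$ from a common distribution, then every rule for identifying which one generated the data has average error at least $1-(\beta+\log2)/\log J$.
\end{itemize}

Fix $\lambda\in[1,2]^d$ with coordinates linearly independent over $\mathbb Q$. For $\rho>0$, let $\mathbb A_\rho$ be the Banach algebra of complex power series $f=\sum_\alpha f_\alpha\zeta^\alpha$ in $\zeta\in\mathbb C^d$ with
\[ \|f\|_\rho:=\sum_\alpha|f_\alpha|\rho^{\lambda'\alpha}<\infty~. \]
The norm decreases when $\rho$ does. Each $f\in\mathbb A_\rho$ is holomorphic and bounded by $\|f\|_\rho$ on the polydisc $\mathbb D_\rho:=\{\zeta:|\zeta_l|<\rho^{\lambda_l}\text{ for all }l\}$. By Cauchy's estimates, it is Lipschitz on $\mathbb D_{\rho/2}$ with constant at most $C_\rho\|f\|_\rho$. By the same estimates, a bounded holomorphic function on $V\times\mathbb D_{2\rho}$, with $V$ open, defines a holomorphic map from $V$ to $\mathbb A_\rho$ whose norm is at most $2^d$ times the bound. The \emph{exponents} of $f$ are the $\alpha$ with $f_\alpha\neq0$. If $f\neq0$, its \emph{initial exponent} is the unique exponent that minimizes $\lambda'\alpha$.

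Given the true density $p_0$, define
\[ B(\epsilon):=\{\theta\in\Theta:h(p_\theta,p_0)\leq\epsilon\}~,\qquad\Psi(z,x):=\min\{x^2/p_0(z),\,x\}\quad(x\geq0)~, \]
with $\Psi(z,x)=x$ if $p_0(z)=0$. For any density $p$,
\begin{equation}\label{eq:psi}
\int\Psi(z,|p-p_0|)\,d\nu\leq6h^2(p,p_0)~.
\end{equation}
Indeed, the ratio of the integrand to $(\sqrt p-\sqrt{p_0})^2$ is $(\sqrt p+\sqrt{p_0})^2/p_0$ when $p\leq2p_0$, and $(\sqrt p+\sqrt{p_0})/(\sqrt p-\sqrt{p_0})$ when $p>2p_0$. Both are at most $(1+\sqrt2)^2<6$.

We say that \emph{Condition} $\mathrm L(K,D)$ holds at $p_0$ if, for every $\epsilon>0$, there are a measurable $R:\mathcal Z\to[0,\infty)$ and a map $\tau:B(\epsilon)\to[0,1]^D$ such that
\begin{equation}\label{eq:L}
\int\Psi(z,R(z))\,d\nu\leq K\epsilon^2\qquad\text{and}\qquad|p_\theta(z)-p_{\theta'}(z)|\leq R(z)\,\|\tau(\theta)-\tau(\theta')\|
\end{equation}
for all $\theta,\theta'\in B(\epsilon)$ and all $z$ outside a single $\nu$-null set. No regularity is required of $\tau$. Lemma \ref{lem:chain} shows that this condition implies \eqref{eq:tail}. Under each of our assumptions $p_\theta(z)$ is continuous in $\theta$, and by Scheff\'e's lemma so is $h(p_\theta,p_0)$. Suprema over $\theta$ are therefore measurable.

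\subsection{Proof of Lemma \ref{lem:generation}}

Suppose the lemma is false. For each $N\geq1$, choose a collection $F_{N,i}=w_{N,i}g(u_{N,i},\cdot)$, $i\in I_N$, for which the conclusion fails with constant $N$. Fix a nonprincipal ultrafilter on the positive integers. ``Almost all $N$'' and limits in $N$ refer to this ultrafilter, so that every bounded sequence converges.

\emph{Claim.} For each $\theta^*\in\bar\Theta$ there are $s$, $\rho$ and $C$ such that, for almost all $N$, there are $s$ indices in $I_N$ with the following property. As a power series in $\zeta=\theta-\theta^*$, every $F_{N,i}$ is a combination of the $s$ selected functions with coefficients of norm at most $C$ in $\mathbb A_\rho$.

The claim leads to a contradiction. The real parts of finitely many of the polydiscs $\theta^*+\mathbb D_{\rho/2}$ cover $\bar\Theta$. Let $J$ be the union of the corresponding sets of selected indices. By Lemma \ref{lem:glue}, for almost all $N$ the inequalities \eqref{eq:gen1}--\eqref{eq:gen2} hold with a constant, and a bound on $|J|$, that do not depend on $N$. This contradicts the choice of the collections once $N$ is large.

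To prove the claim we proceed in stages. Stage $s\geq0$ consists of the following objects:
\begin{itemize}
\item a bounded sequence $v_N$ in a finite-dimensional complex space, with limit $v^*$;
\item functions $E_1,\dots,E_s$ holomorphic near $(v^*,0)$, such that each $E_j(v^*,\cdot)$ is nonzero and its initial exponent $\alpha_j$ lies outside $\Gamma_{j-1}$, where $\Gamma_j:=\bigcup_{l\leq j}(\alpha_l+\mathbb N^d)$;
\item a function $H(v,u,\zeta)=\sum_\alpha H_\alpha(v,u)\zeta^\alpha$ holomorphic near $\{v^*\}\times\mathcal U\times\{0\}$, with $H_\alpha=0$ for $\alpha\in\Gamma_s$;
\item for almost all $N$, a choice of $s$ indices in $I_N$ and numbers $c_{N,1},\dots,c_{N,s}>0$.
\end{itemize}
Write $e_{N,j}:=E_j(v_N,\cdot)$ and $r_{N,i}:=w_{N,i}H(v_N,u_{N,i},\cdot)$. We require that, for some $\rho$ and $C$, the following hold for almost all $N$, all $i\in I_N$ and all $j\leq s$:
\begin{enumerate}
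\item[(a)] $F_{N,i}-r_{N,i}$ and $c_{N,j}e_{N,j}$ are combinations of the $s$ selected functions with coefficients of norm at most $C$ in $\mathbb A_\rho$;
\item[(b)] $\|r_{N,i}\|_\rho\leq Cc_{N,j}$.
\end{enumerate}
Both properties persist when $\rho$ is decreased. Below, $C$ may increase from line to line but never depends on $N$ or $i$. Stage $0$ has no parameter $v$, and $H$ is the holomorphic extension of $g(u,\theta^*+\zeta)$.

Suppose stage $s$ has been constructed. Apply Lemma \ref{lem:content} to $H$, let $\mathcal A$ be the resulting finite set of exponents, and put
\[ c_N:=\max_{i\in I_N}\max_{\alpha\in\mathcal A}|w_{N,i}H_\alpha(v_N,u_{N,i})|~. \]
After decreasing $\rho$, for almost all $N$,
\begin{equation}\label{eq:pivot}
\|r_{N,i}\|_\rho\leq Cc_N\ \text{ for all }i\in I_N~,\qquad c_N\leq Cc_{N,j}\ \text{ for all }j\leq s~.
\end{equation}
The first bound comes from Lemma \ref{lem:content}. The second follows from (b) and $|f_\alpha|\leq\rho^{-\lambda'\alpha}\|f\|_\rho$. If $c_N=0$ for almost all $N$, then all the $r_{N,i}$ vanish and (a) proves the claim.

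Otherwise $c_N>0$ for almost all $N$, and we construct stage $s+1$. Select an index $i_N$ that attains $c_N$, and set
\[ c_{N,s+1}:=c_N~,\qquad\tilde u_N:=u_{N,i_N}~,\qquad\beta_N:=\big(w_{N,i_N}H_\alpha(v_N,\tilde u_N)/c_N\big)_{\alpha\in\mathcal A}~. \]
The new parameter is $\tilde v_N:=(v_N,\tilde u_N,\beta_N)$. Its limit $\tilde v^*=(v^*,u^*,\beta^*)$ has $u^*\in\mathcal U$ and $\|\beta^*\|=1$. Regard $E_1,\dots,E_s$ as functions of the new parameter. With $B_\alpha$ the functions that Lemma \ref{lem:content} provides near $(v^*,u^*,0)$, define
\[ E_{s+1}\big((v,\tilde u,\beta),\zeta\big):=\sum_{\alpha\in\mathcal A}\beta_\alpha B_\alpha(v,\tilde u,\zeta)~. \]
Then $e_{N,s+1}=r_{N,i_N}/c_N$ for almost all $N$. The Taylor coefficients of $E_{s+1}(\tilde v^*,\cdot)$ are the limits of those of $e_{N,s+1}$. They therefore equal $\beta^*_\alpha$ for $\alpha\in\mathcal A$ and vanish on $\Gamma_s$. Thus $E_{s+1}(\tilde v^*,\cdot)$ is nonzero and $\alpha_{s+1}\notin\Gamma_s$. Moreover,
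\[ c_{N,s+1}e_{N,s+1}=F_{N,i_N}-(F_{N,i_N}-r_{N,i_N}) \]
is a combination of the $s+1$ selected functions with bounded coefficients.

Now apply Lemma \ref{lem:division} to $E_1,\dots,E_{s+1}$. Take $\rho$ small enough that $(v,u)\mapsto H(v,u,\cdot)$ is also a holomorphic map into $\mathbb A_\rho$ near $\{v^*\}\times\mathcal U$. For $\tilde v=(v,\tilde u,\beta)$, define
\[ \tilde H(\tilde v,u,\cdot):=Q_0(\tilde v)H(v,u,\cdot)~. \]
This function is holomorphic near $\{\tilde v^*\}\times\mathcal U\times\{0\}$ and has no exponent in $\Gamma_{s+1}$. By linearity, the new remainders are $\tilde r_{N,i}=Q_0(\tilde v_N)r_{N,i}$, and
\[ r_{N,i}-\tilde r_{N,i}=\sum_{j=1}^{s+1}\frac{Q_j(\tilde v_N)r_{N,i}}{c_{N,j}}\;c_{N,j}e_{N,j}~. \]
By \eqref{eq:pivot}, each fraction has norm at most $C$, which gives (a) at stage $s+1$. Also by \eqref{eq:pivot}, $\|\tilde r_{N,i}\|_\rho\leq Cc_{N,j}$ for all $j\leq s+1$, which gives (b).

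By Dickson's lemma the construction cannot continue indefinitely. At some stage, therefore, $c_N=0$ for almost all $N$, and the claim follows. \qed

\subsection{Proof of Theorem \ref{thm:compact}}

By Lemma \ref{lem:chain}, it suffices to verify Condition $\mathrm L(K,D)$ with $K$ and $D$ depending only on $(g,\mathcal U,\bar\Theta)$. We first absorb $p_0$ into the bounded statistic. Define
\[ G((u,x),\theta):=xg(u,\theta)-(1-x)~,\qquad(u,x)\in\mathcal U\times[0,1]~. \]
With $\tilde w:=w+p_0$ and $\tilde\xi:=(\xi,w/\tilde w)$, where $0/0:=0$, we have $p_\theta-p_0=\tilde w\,G(\tilde\xi,\theta)$. Let $N$ be the integer that Lemma \ref{lem:generation} assigns to $G$.

Fix $\epsilon$ with $B(\epsilon)$ nonempty, and let $B_0$ be a countable dense subset of $B(\epsilon)$. The envelope
\[ R_0(z):=\sup_{\theta\in B(\epsilon)}|p_\theta(z)-p_0(z)| \]
is finite and measurable. For $z\in\mathcal Z_+:=\{R_0>0\}$, put $F_z:=\tilde w(z)G(\tilde\xi(z),\cdot)/R_0(z)$. Lemma \ref{lem:generation} applies to any finite collection of the $F_z$, and $\sup_{B(\epsilon)}|F_z|=1$.

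\emph{Step 1: the size of the envelope.} This step bounds an analog of the capacity function of Alexander (1987). It parallels the bound on the disagreement coefficient by the star number in Hanneke and Yang (2015).

Let $\Lambda$ be the $\sigma$-finite measure on $\mathcal Z_+$ with $\nu$-density $\Psi(z,R_0(z))$. For $\theta\in B_0$, let $\mathcal Z_\theta:=\{z\in\mathcal Z_+:|F_z(\theta)|\geq1/(2N)\}$. The function $\Psi$ is increasing in $x$, and $\Psi(z,cx)\leq c^2\Psi(z,x)$ for $c\geq1$. Hence \eqref{eq:psi} gives
\begin{equation}\label{eq:small}
\Lambda(\mathcal Z_\theta)\leq4N^2\int\Psi(z,|p_\theta-p_0|)\,d\nu\leq24N^2\epsilon^2~.
\end{equation}
Enumerate $B_0$, and let $\theta(z)$ be its first element with $|F_z(\theta(z))|>1/2$. Consider any $z_0,\dots,z_N\in\mathcal Z_+$. Some index $i\in\{0,\dots,N\}$ lies outside the set $J$ of Lemma \ref{lem:generation}. Evaluating \eqref{eq:gen1} at $\theta(z_i)$ shows that $z_j\in\mathcal Z_{\theta(z_i)}$ for some $j\neq i$.

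Take any measurable $W$ with $0<\Lambda(W)<\infty$, and draw $z_0,\dots,z_N$ independently from $\Lambda(\cdot\cap W)/\Lambda(W)$. A union bound over the ordered pairs $(i,j)$ and \eqref{eq:small} yield $1\leq N(N+1)\cdot24N^2\epsilon^2/\Lambda(W)$. Since $W$ was arbitrary,
\begin{equation}\label{eq:env}
\int\Psi(z,R_0(z))\,d\nu\leq24N^3(N+1)\epsilon^2~.
\end{equation}

\emph{Step 2: the parametrization.} Consider maps $\sigma:B(\epsilon)\to[-1,1]^N$ that satisfy
\begin{equation}\label{eq:param}
|F_z(\theta)-F_z(\theta')|\leq N\|\sigma(\theta)-\sigma(\theta')\|+N\|\theta-\theta'\|\qquad\text{for all }\theta,\theta'\in B(\epsilon)~.
\end{equation}
For each $z$, these maps form a closed subset of the compact product space $([-1,1]^N)^{B(\epsilon)}$. Any finitely many of these subsets have a common point: by \eqref{eq:gen2}, we may take $\sigma=(F_j)_{j\in J}$, padded with zeros. Thus a single $\sigma$ satisfies \eqref{eq:param} for all $z\in\mathcal Z_+$.

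Choose $c\geq1$ with $\bar\Theta\subseteq[-c,c]^d$. Let $\tau(\theta)\in[0,1]^{N+d}$ be the image of $(\sigma(\theta),\theta)$ under the coordinatewise map $x\mapsto(x+c)/(2c)$, and let $R:=4cNR_0$. Multiplying \eqref{eq:param} by $R_0(z)$ gives the second part of \eqref{eq:L}, which is trivial off $\mathcal Z_+$. The first part follows from \eqref{eq:env}, with $K=(4cN)^2\cdot24N^3(N+1)$.

The bound on $\mathcal R_n$ follows by integrating \eqref{eq:tail}. \qed

\subsection{Proof of Theorem \ref{thm:envelope}}

By the Cauchy--Schwarz inequality, $M$ is integrable. For $\omega=(\theta,\theta_0)\in\Omega^2$ and measurable $W\subseteq\mathcal Z$, define
\[ \Delta_z(\omega):=p_\theta(z)-p_{\theta_0}(z)~,\qquad m_W(\omega):=\int_W\Delta_z(\omega)\,d\nu(z)~. \]
Fix $\omega^*\in\Theta^2$ and work with power series in the $2d$ variables $\omega-\omega^*$. Let $\mathcal I$ be the ideal generated by the germs of all the $m_W$. By Dickson's lemma, there are nonzero $E_1,\dots,E_s\in\mathcal I$, with initial exponents $\alpha_j$, such that $\Gamma:=\bigcup_j(\alpha_j+\mathbb N^{2d})$ contains the initial exponent of every nonzero element of $\mathcal I$. We take $s=0$ if $\mathcal I=\{0\}$.

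Apply Lemma \ref{lem:division} with no parameter $v$. Take $\rho$ so small that $\|\Delta_z\|_\rho\leq CM(z)$ and each $E_j$ is a combination, with coefficients in $\mathbb A_\rho$, of finitely many $m_W$. The series $Q_0m_W=m_W-\sum_jE_jQ_jm_W$ belongs to $\mathcal I$ and has no exponent in $\Gamma$, so it is zero. A bounded operator commutes with Bochner integrals in the separable space $\mathbb A_\rho$. Hence $\int_WQ_0\Delta_z\,d\nu=0$ for every $W$, and $Q_0\Delta_z=0$ for almost every $z$. For such $z$,
\[ \Delta_z=\sum_jE_j\,Q_j\Delta_z \]
is a combination of a fixed finite collection of the $m_W$, with coefficients of norm at most $CM(z)$.

Cover $\Theta^2$ by finitely many of the polydiscs $\omega^*+\mathbb D_{\rho/2}$. Let $m=(m_{W_1},\dots,m_{W_l})$ list all the functions that occur. By Lemma \ref{lem:glue}, for $z$ outside a single null set and all $\theta,\theta',\theta_0\in\Theta$,
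\[ |p_\theta(z)-p_{\theta'}(z)|\leq CM(z)\big\{\|m(\theta,\theta_0)-m(\theta',\theta_0)\|+\|\theta-\theta'\|\,\|m(\theta,\theta_0)\|\big\}~. \]
Let $p_0=p_{\theta_0}$. Total variation distance is at most $h$, so $\|m(\theta,\theta_0)\|\leq\epsilon$ on $B(\epsilon)$. Let $\tau(\theta)$ be a fixed affine rescaling of $(m(\theta,\theta_0)/\epsilon,\theta)$ into $[0,1]^{l+d}$, and let $R:=C'\epsilon M$ for a large enough constant $C'$. The second part of \eqref{eq:L} then holds. So does the first, since
\[ \int\Psi(z,R)\,d\nu\leq(C'\epsilon)^2\sup_{\theta\in\Theta}\int M^2/p_\theta\,d\nu~. \]
None of the constants depends on $\theta_0$, and Lemma \ref{lem:chain} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:tilt}}

Fix $n$ and $t$, and let $L:=A(\log n+t)\geq1$. Replace each observation with $\|T(Z_i)\|>L$ by a new point $*$, to which the dominating measure gives unit mass. The censored observations have density $\tilde p_\theta$, which equals $p_\theta$ on $\{\|T\|\leq L\}$ and satisfies
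\[ \tilde p_\theta(*)=P_\theta\{\|T\|>L\}\leq Ae^{-t}/n~. \]
Hence $h^2(p_\theta,p_0)\leq h^2(\tilde p_\theta,\tilde p_0)+2A/n$. With probability at least $1-Ae^{-t}$, no observation is censored. On that event $S_n\leq\tilde S_n+A/8$, where $\tilde S_n$ is the statistic \eqref{eq:Sn} for the censored model.

Cover $[-A,A]^{km}$ by at most $(2AL)^{km}$ cubes of side $2/L$. Fix one of them, with center $(\eta_1^0,\dots,\eta_k^0)$, and consider the submodel of those $\theta$ for which $(\eta_j(\theta))_{j\leq k}$ lies in this cube. Index the submodel by $(\theta,v,\pi)$, where
\[ v_j:=L(\eta_j(\theta)-\eta_j^0)\in[-1,1]^m~,\qquad\pi:=\tilde p_\theta(*)\in[0,1]~. \]
For $(u,\beta,x)\in\mathcal U\times[0,1]^{k+1}\times[-1,1]^m$, define
\[ G\big((u,\beta,x),(\theta,v,\pi)\big):=\beta_0\pi+\sum_{j=1}^k\beta_j\,g_j(u,\theta)\exp(v_j'x)~. \]
The function $G$ is analytic on a compact set, and neither $G$ nor that set depends on $n$, $t$ or the cube.

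The submodel satisfies Assumption \ref{ass:compact} with this $G$. Indeed, for $\|T(z)\|\leq L$, let $e_j:=\exp\{(\eta_j^0)'T(z)\}$, and take the weight $w(z)\sum_le_l$ and the statistic
\[ u=\xi(z)~,\qquad\beta_0=0~,\qquad\beta_j=\frac{e_j}{\sum_le_l}~,\qquad x=T(z)/L~. \]
At $*$, take weight one, $\beta=(1,0,\dots,0)$, and any $u$ and $x$.

Theorem \ref{thm:compact} does not require $\tilde p_0$ to belong to the submodel. It therefore applies to every submodel with the same constant $C_0$, and a union bound gives
\[ P\big\{\tilde S_n>C_0\big(t+km\log(2AL)\big)\big\}\leq C_0e^{-t}~. \]
The theorem follows because $\log L\leq\log A+\log\log n+t$ and $\log\log n\geq\log\log3>0$. \qed

\subsection{Proof of Theorem \ref{thm:gaussian}}

\emph{Upper bounds.} If $b\geq2a$, apply Theorem \ref{thm:tilt}. If $b<2a$, choose $a_1<a$ and $b_1>b$ with $b_1<2a_1$. Since the means are bounded, $p_\theta(y)\geq c\exp(-y'y/(2a_1))$ for all $\theta\in\Theta$. The formula for $p_\theta$ is holomorphic on a small bounded complex neighborhood of $\Theta$. We may take this neighborhood so that the real parts of the matrices $\Sigma_j^{-1}$ have eigenvalues at least $(1/b+1/b_1)/2$. On it, $|p_\theta(y)|\leq M(y):=C\exp(-y'y/(2b_1))$. Because $1/b_1>1/(2a_1)$, Assumption \ref{ass:envelope} holds and Theorem \ref{thm:envelope} applies.

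\emph{Lower bound of order $1/n$.} The model contains $N(0,aI)$ and $N(\mu,aI)$ for a vector $\mu$ of length $\min\{r,\sqrt a\}/\sqrt n$. Their squared Hellinger distance is at least $c/n$. The Kullback--Leibler divergence between their $n$-fold products is at most $1/2$, so by Pinsker's inequality any test between them has average error at least $1/4$. This gives the lower bound $c/n$ for all $n$. It remains to treat $b\geq2a$, and we may take $n$ large.

\emph{Lower bound of order $(\log\log n)/n$.} Rescale so that $a=1$, and continue to write $r$ for the rescaled radius. In the construction below, the last $q-1$ coordinates are independent standard normal under every hypothesis, so we display only the first. Let $\phi$ be the standard normal density, and set
\[ \gamma:=(\log n)^{-1/3}~,\qquad\sigma^2:=\frac2{1+\gamma}\in(1,2)~,\qquad J:=\Big\lfloor\frac r{4\sqrt\gamma}\Big\rfloor~,\qquad\epsilon^2:=\frac{\log J}{4n}~. \]
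For $1\leq j\leq J$, let $\mu_j:=4j\sqrt\gamma/(1+\gamma)\leq r$ and $\phi_j:=\phi(\cdot;\mu_j,\sigma^2)$. Completing the square gives $\phi_j^2/\phi=V_j\psi_j$, where $\psi_j$ is the $N(4j/\sqrt\gamma,1/\gamma)$ density and
\[ V_j=\frac1{\sigma^2\sqrt\gamma}\exp\Big\{\frac{(1+\gamma)\mu_j^2}{2\gamma}\Big\}\geq\frac1{2\sqrt\gamma}~. \]
Define $p_j:=(1-\pi_j)\phi+\pi_j\phi_j$ with $\pi_j:=\epsilon/\sqrt{V_j}$. These densities belong to the model, and
\begin{equation}\label{eq:score}
\frac{p_j-\phi}{\sqrt\phi}=\epsilon\Big(\sqrt{\psi_j}-\sqrt{\phi/V_j}\Big)~.
\end{equation}
The Kullback--Leibler divergence of $p_j$ from $\phi$ is at most the $\chi^2$ divergence, which equals $\pi_j^2(V_j-1)\leq\epsilon^2$.

The intervals $I_j:=[(4j-2)/\sqrt\gamma,(4j+2)/\sqrt\gamma)$ satisfy $\int_{I_j}\psi_j\geq0.95$ and $\int_{I_j}\psi_l\leq0.025$ for $l\neq j$. On their union, $|y|=O((\log n)^{1/3})$, so $1/\phi(y)=n^{o(1)}$. Since $\psi_l\leq1$, for large $n$ we have $p_l/\phi\leq1+\epsilon\sqrt{\psi_l/\phi}\leq2$ on this union, for every $l$. By \eqref{eq:score} and the triangle inequality in $L^2(I_j)$, for $l\neq j$ and large $n$,
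\[ h^2(p_j,p_l)\geq\int_{I_j}\frac{(p_j-p_l)^2}{8\phi}\geq\frac{\epsilon^2}8\Big(\sqrt{0.95}-\sqrt{0.025}-V_j^{-1/2}-V_l^{-1/2}\Big)^2\geq\frac{\epsilon^2}{16}~. \]
Given an estimator $\hat p$, select the $p_j$ nearest to it in $h$. This rule errs only if $\hat p$ is at distance at least $\epsilon/8$ from the true density. By Fano's inequality, its average error is at least $1-(n\epsilon^2+\log2)/\log J$, which is at least $1/2$ once $J\geq16$. The minimax risk is therefore at least $\epsilon^2/128$. Finally, $\log J\sim\frac16\log\log n$. \qed

\section{Auxiliary Lemmas for Section \ref{sec:finite}}

The first two lemmas are standard in analytic geometry. We prove them because we need their dependence on parameters.

\begin{lemma}\label{lem:division}
Let $E_1,\dots,E_s$ be holomorphic near $(v^*,0)$. Suppose each $E_j(v^*,\cdot)$ is nonzero with initial exponent $\alpha_j$, and let $\Gamma:=\bigcup_j(\alpha_j+\mathbb N^d)$. For every sufficiently small $\rho$, there are a neighborhood $V$ of $v^*$ and bounded holomorphic maps $Q_0,\dots,Q_s$ from $V$ to the bounded linear operators on $\mathbb A_\rho$ such that, for $v\in V$ and $f\in\mathbb A_\rho$,
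\[ f=\sum_{j=1}^sE_j(v,\cdot)\,Q_j(v)f+Q_0(v)f~, \]
and $Q_0(v)f$ has no exponent in $\Gamma$.
\end{lemma}

\begin{proof}
Assign each $\alpha\in\Gamma$ to the first $j$ with $\alpha\in\alpha_j+\mathbb N^d$. This decomposes $f$ as $\sum_j\zeta^{\alpha_j}\Pi_jf+\Pi_0f$, where the $\Pi_j$ are linear, $\Pi_0f$ has no exponent in $\Gamma$, and
\[ \sum_j\rho^{\lambda'\alpha_j}\|\Pi_jf\|_\rho+\|\Pi_0f\|_\rho=\|f\|_\rho~. \]
Let $\kappa_j$ be the coefficient of $\zeta^{\alpha_j}$ in $E_j(v^*,\cdot)$, and define $\Phi(v)f:=\sum_j\kappa_j^{-1}E_j(v,\cdot)\Pi_jf+\Pi_0f$. The operator norm of $\Phi(v)-\mathrm{Id}$ is at most
\[ \max_j\rho^{-\lambda'\alpha_j}\big\|\kappa_j^{-1}E_j(v,\cdot)-\zeta^{\alpha_j}\big\|_\rho~. \]
At $v=v^*$, every exponent $\alpha$ of the $j$th difference has $\lambda'\alpha>\lambda'\alpha_j$. By dominated convergence, the bound tends to zero as $\rho\to0$. For each small $\rho$, it is therefore at most $1/2$ on a neighborhood $V$ of $v^*$. On $V$, the inverse $\Phi(v)^{-1}$ exists, is holomorphic in $v$, and has norm at most $2$. Set $Q_j(v):=\kappa_j^{-1}\Pi_j\Phi(v)^{-1}$ for $j\geq1$, and $Q_0(v):=\Pi_0\Phi(v)^{-1}$.
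\end{proof}

\begin{lemma}\label{lem:content}
Let $H=\sum_\alpha H_\alpha(v,u)\zeta^\alpha$ be holomorphic near $\{v^*\}\times\mathcal U\times\{0\}$, with $\mathcal U$ compact. There is a finite set $\mathcal A\subset\mathbb N^d$ such that, near each $(v^*,u^*,0)$ with $u^*\in\mathcal U$,
\[ H(v,u,\zeta)=\sum_{\alpha\in\mathcal A}H_\alpha(v,u)B_\alpha(v,u,\zeta) \]
for holomorphic functions $B_\alpha$ that may depend on $u^*$. Moreover, for some $\rho$ and $C$, we have $\|H(v,u,\cdot)\|_\rho\leq C\max_{\alpha\in\mathcal A}|H_\alpha(v,u)|$ for all $u\in\mathcal U$ and all $v$ in a neighborhood of $v^*$.
\end{lemma}

\begin{proof}
In the ring of germs at $(v^*,u^*,0)$, let $\mathcal I$ be the ideal generated by all the $H_\alpha$. The ring is Noetherian, so finitely many of them generate $\mathcal I$. For every $l$, the difference $H-\sum_{|\alpha|<l}H_\alpha\zeta^\alpha$ belongs to $\mathfrak m^l$. By Krull's theorem, $H\in\mathcal I$. This gives the representation, with bounded $B_\alpha$, on a product neighborhood of $(v^*,u^*,0)$. Finitely many such neighborhoods cover $\{v^*\}\times\mathcal U\times\{0\}$. Let $\mathcal A$ contain all the exponents they use, and set the unused $B_\alpha$ equal to zero. The last claim follows from Cauchy's estimates for the $B_\alpha$.
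\end{proof}

\begin{lemma}\label{lem:glue}
Fix a compact set $\mathcal K$ in a Euclidean space, a finite open cover of $\mathcal K$, and an integer $s$. There is $C<\infty$ with the following property. Let $F:\mathcal K\to\mathbb R$, $\mathbf F=(F_1,\dots,F_s):\mathcal K\to\mathbb R^s$ and $M\geq0$. Suppose that on the intersection of $\mathcal K$ with each set of the cover, $F=\sum_jq_jF_j$ for complex-valued functions $q_j$ that are bounded by $M$ and $M$-Lipschitz. Then, for all $\theta,\theta'\in\mathcal K$,
\[ |F(\theta)|\leq CM\|\mathbf F(\theta)\|~,\qquad|F(\theta)-F(\theta')|\leq CM\big\{\|\mathbf F(\theta)-\mathbf F(\theta')\|+\|\theta-\theta'\|\,\|\mathbf F(\theta)\|\big\}~. \]
\end{lemma}

\begin{proof}
The first inequality holds with $C=s$. Let $\delta>0$ be a Lebesgue number of the cover. If $\|\theta-\theta'\|<\delta$, both points lie in one set of the cover, and the second inequality follows from
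\[ F(\theta)-F(\theta')=\sum_jq_j(\theta')\{F_j(\theta)-F_j(\theta')\}+\sum_j\{q_j(\theta)-q_j(\theta')\}F_j(\theta)~. \]
Otherwise, use $|F(\theta)|+|F(\theta')|\leq sM\{2\|\mathbf F(\theta)\|+\|\mathbf F(\theta)-\mathbf F(\theta')\|\}$ and $1\leq\|\theta-\theta'\|/\delta$.
\end{proof}

\section{An Auxiliary Lemma for Section \ref{sec:rates}}

The following is a direct form of the usual chaining and peeling argument for likelihood ratios; compare Birg\'e and Massart (1993) and van de Geer (2000).

\begin{lemma}\label{lem:chain}
If Condition $\mathrm L(K,D)$ holds at $p_0$, then \eqref{eq:tail} holds with a constant that depends only on $K$ and $D$.
\end{lemma}

\begin{proof}
Let $\bar p_\theta:=(p_\theta+p_0)/2$ and $f_\theta:=\log(\bar p_\theta/p_0)$, and write $\mathbb Gf:=\sum_{i\leq n}\{f(Z_i)-Ef(Z_i)\}$. We have $\log(p_\theta/p_0)\leq2f_\theta$. From $\log x\leq2(\sqrt x-1)$ and $|\sqrt{\bar p_\theta}-\sqrt{p_0}|\geq|\sqrt{p_\theta}-\sqrt{p_0}|/4$, we also have $Ef_\theta\leq-h^2(\bar p_\theta,p_0)\leq-h^2(p_\theta,p_0)/16$. Therefore
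\begin{equation}\label{eq:basic}
S_n\leq\sup_{\theta\in\Theta}\big\{2\,\mathbb Gf_\theta-nh^2(p_\theta,p_0)/16\big\}~.
\end{equation}
We will show that, for every $\epsilon>0$ and with $s:=n\epsilon^2$,
\begin{equation}\label{eq:shell}
P\Big\{\sup_{\theta\in B(\epsilon)}\mathbb Gf_\theta\geq s/64\Big\}\leq Ce^{-s/C}~.
\end{equation}
This suffices. If $S_n>t$, then the expression in braces in \eqref{eq:basic} exceeds $t$ at some $\theta$. Let $s$ be the smallest of $t,2t,4t,\ldots$ with $nh^2(p_\theta,p_0)\leq s$. Then $\mathbb Gf_\theta\geq s/64$. Summing \eqref{eq:shell} over these values of $s$ proves \eqref{eq:tail} for $t\geq1$, and smaller $t$ are covered by increasing $C$.

To prove \eqref{eq:shell}, let $\eta:=1/200$. Choose an integer $j_0\geq0$ such that $\delta:=2^{-j_0}$ satisfies $\delta(K+1)\leq\eta/4$. By increasing $C$, we may assume $s\geq8(D+1)/\eta$. Let $\kappa:=R/p_0$. By \eqref{eq:L},
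\begin{equation}\label{eq:incr}
E\min\{\kappa^2,\kappa\}\leq K\epsilon^2~,\qquad|f_\theta-f_{\theta'}|\leq\log\big(1+\kappa\|\tau(\theta)-\tau(\theta')\|\big)\quad\text{for }\theta,\theta'\in B(\epsilon)~.
\end{equation}
Use nested partitions of $[0,1]^D$ into $2^{jD}$ dyadic cubes of side $2^{-j}$. For each cube that meets $\tau(B(\epsilon))$, choose one representative in $B(\epsilon)$. Let $\theta_j$ denote the representative of the level-$j$ cube that contains $\tau(\theta)$. We telescope on $\{\kappa\leq1\}$, where the series converges uniformly, and use \eqref{eq:incr} directly on $\{\kappa>1\}$. This gives
\[ \sup_{\theta\in B(\epsilon)}\mathbb Gf_\theta\leq U_1+U_2+\sum_{j>j_0}W_j~, \]
where
\begin{align*}
U_1&:=\max_\theta\mathbb Gf_{\theta_{j_0}}~,\\
U_2&:=\sum_{i\leq n}\log(1+\delta\kappa(Z_i))\,1\{\kappa(Z_i)>1\}+\delta Ks~,\\
W_j&:=\max_\theta\mathbb G\big[(f_{\theta_j}-f_{\theta_{j-1}})1\{\kappa\leq1\}\big]~.
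\end{align*}

For $U_1$, let $x:=|p_\theta/p_0-1|$ and note that $|f_\theta|\leq\log(1+x)$. For $0\leq c\leq1$,
\[ e^{cf_\theta}-1-cf_\theta\leq c^2\big(e^{|f_\theta|}-1-|f_\theta|\big)\leq c^2\big(x-\log(1+x)\big)\leq c^2\min\{x^2,x\}~. \]
By \eqref{eq:psi}, $E\exp(c\,\mathbb Gf_\theta)\leq\exp(6c^2s)$ for $\theta\in B(\epsilon)$. Taking $c=\eta/12$ yields $P\{U_1\geq\eta s\}\leq2^{j_0D}e^{-\eta^2s/24}$.

For $U_2$, \eqref{eq:incr} gives $Ee^{U_2}\leq e^{2\delta Ks}$. Hence $P\{U_2\geq\eta s\}\leq e^{-\eta s/2}$.

The maximum in $W_j$ is over at most $2^{jD}$ functions. After multiplication by $2^{j-1}$, each is bounded in absolute value by one and has second moment at most $K\epsilon^2$. Since $e^y\leq1+y+y^2$ for $|y|\leq1$,
\[ P\big\{2^{j-1}W_j\geq(K+1)s+j(D+1)\big\}\leq2^{jD}e^{-s-j(D+1)}\leq e^{-s-j}~. \]
Outside an event of probability at most $e^{-s}$, it follows that
\[ \sum_{j>j_0}W_j\leq2\delta(K+1)s+4(D+1)\leq\eta s~. \]
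Because $3\eta<1/64$, the three bounds together prove \eqref{eq:shell}.
\end{proof}

\end{document}
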